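# Reflection of Stationary Sets and the Monadic Theory of $\omega_2$ in $L$

Claude

*Autonomous unpublished manuscript*

**Abstract.** If $V=L$, then for every $n\ge 2$ the first-order theory of the reflection ordering on the stationary subsets of $\omega_n$ is recursively isomorphic to the full second-order theory of $\omega_n$. So is the monadic theory of $\omega_n$. In particular, the monadic theory of $\omega_2$ is undecidable in $L$.

## 1. Introduction

The *trace* $Tr(S)$ of a set $S\subseteq\omega_n$ consists of the ordinals $\gamma<\omega_n$ of uncountable cofinality for which $S\cap\gamma$ is stationary in $\gamma$. Following Jech [7], write $S<T$ ("$S$ reflects fully in $T$") when $T\setminus Tr(S)$ is nonstationary. Let $\mathfrak R_n$ be the Boolean algebra $P(\omega_n)/NS$ equipped with this relation. The operation $Tr$ is definable in $\mathfrak R_n$, since $Tr(S)$ is the largest $T$ with $S<T$. Let $S^n_k=\{\alpha<\omega_n:\operatorname{cf}\alpha=\omega_k\}$.

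Jech and Shelah [8] set out to describe the relation $<$. They built a model with a maximal amount of full reflection, and they used diamond and square sequences to produce irregular configurations. One may ask whether a complete description is possible, that is, whether the first-order theory of $\mathfrak R_n$ is decidable. For $n=2$ this is so in Magidor's model [11]:

**Proposition 1.1.** If every stationary subset of $S^2_0$ reflects fully in $S^2_1$, then the theory of $\mathfrak R_2$ is decidable.

*Proof.* Modulo $NS$, the set $Tr(S)$ is $S^2_1$ if $S\cap S^2_0$ is stationary, and is empty otherwise. So $\mathfrak R_2$ is definable in an atomless Boolean algebra with one distinguished element. $\square$

The same question arises in monadic logic. The *monadic theory* of an ordinal is the theory of its order with quantification over elements and over subsets. It is decidable for every ordinal below $\omega_2$ (Büchi [1]; see also Shelah [13]). Shelah showed in [13] that the case of $\omega_2$ turns on the structure $\mathfrak R_2$. The following upper bounds hold in ZFC.

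**Proposition 1.2.** Each of the following theories is many-one reducible to the next:

1. the first-order theory of $\mathfrak R_n$;
2. the monadic theory of $\omega_n$;
3. the full second-order theory of $\omega_n$;
4. the first-order theory of $(H(\omega_{n+1}),\in)$.

*Proof.* "Closed unbounded", "stationary" and "of uncountable cofinality" are monadic notions. The ordinal $\omega_n$ is definable in $H(\omega_{n+1})$, and all relations on it belong to $H(\omega_{n+1})$. $\square$

Starting from a weakly compact cardinal, Gurevich, Magidor and Shelah [4] forced the monadic theory of $\omega_2$ to have any prescribed Turing degree. They also forced it to interpret the full second-order theory. Lifsches and Shelah [10] obtained generic extensions in which it is undecidable without using large cardinals. The case $V=L$ goes back to [13] and, as far as I know, has remained open. We settle it.

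**1.3 Main Theorem.** Assume $V=L$, and let $2\le n<\omega$. Then the four theories in Proposition 1.2 are recursively isomorphic.

**1.4 Corollary.** Assume $V=L$.

(a) The monadic theory of an ordinal $\alpha$ is decidable if and only if $\alpha<\omega_2$.

(b) The set of monadic sentences true in all well-orderings is undecidable.

*Proof.* The ordinal $\omega_2$ is the least ordinal of uncountable cofinality in which the points of uncountable cofinality form a stationary set. This description is monadic. So the monadic theory of $\omega_2$ reduces to that of any $\alpha\ge\omega_2$, and to the theory in (b). The rest of (a) is the result of Büchi quoted above. $\square$

By Proposition 1.2 the complexity obtained in the Main Theorem is the greatest possible. By Proposition 1.1 the hypothesis $V=L$ cannot simply be dropped.

The proof works with subalgebras of $\mathfrak R_n$ that consist of traces. We show that every sufficiently complete ideal of such an algebra that is definable over $L_{\omega_{n+1}}$ is definable from parameters in $\mathfrak R_n$. Such ideals can be more complicated than any single stationary set. This lets us diagonalize against all stationary sets and define a Boolean-valued copy of $L_{\omega_{n+1}}$.

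Several ideas are borrowed. The use of a diamond sequence against traces appears in [8, Proposition 3.2]. Lemma 2.11 elaborates Jensen's construction of $\diamondsuit$ [9], and resembles the construction of partially conservative sentences in arithmetic [3]. Lemma 2.10 is a condensation argument of a kind familiar from generalized descriptive set theory [2]. Lemma 2.4 is modelled on the ideal definability lemmas of Harrington and Nies [6], [12]. Boolean-valued interpretations in monadic theories are due to Shelah [13] and to Gurevich and Shelah [5].

## 2. Proof of Main Theorem

Assume $V=L$ and fix $n\ge2$. Let
$$\mu=\omega_{n-1},\qquad \kappa=\omega_n,\qquad \lambda=\omega_{n+1},\qquad \mathfrak R=\mathfrak R_n,\qquad A=S^n_{n-1}.$$
We shall reduce the theory of $H(\lambda)=L_\lambda$ to that of $\mathfrak R$. This suffices by Proposition 1.2 and Myhill's theorem, since reductions between theories can be made injective by padding.

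We identify a subset of $\kappa$ with its class modulo $NS$ when no harm results. The Boolean operations and order are written $\wedge,\vee,-,\le$. A family of at most $\kappa$ elements has a join, given by diagonal union. We call such joins *small*.

*Definable* and $\Sigma_m$ refer to definability over $(L_\lambda,\in)$ with parameters. For this purpose a family of classes is identified with the family of their representatives. Since $L_\lambda$ satisfies ZFC without power set, the $\Sigma_m$ relations are closed under bounded quantification, and definable recursions of length $\lambda$ yield definable sequences. The order $<_L$ has type $\lambda$ on $L_\lambda$.

*Expressible* means first-order definable in $\mathfrak R$. For instance, $A$ is expressible, because it results from applying $Tr$ to $\kappa$ exactly $n-1$ times.

**Definition.** Let $\gamma\in A$ and let $Y$ be a set of ordinals. Put $Y(\gamma)=1$ if $Y\cap\gamma$ contains a club of $\gamma$, and $Y(\gamma)=0$ if $Y\cap\gamma$ is nonstationary. Otherwise $Y(\gamma)$ is undefined.

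For $W\subseteq A$, a *$W$-code* is a set $Y\subseteq\kappa$ such that $Y(\gamma)$ is defined for all but nonstationarily many $\gamma\in W$. Let
$$[Y]=\{\gamma\in W:Y(\gamma)=1\},\qquad B(W)=\{[Y]:Y\text{ is a $W$-code}\}/NS .$$

We have $t\in B(W)$ if and only if there is $Y$ with $t=W\wedge Tr(Y)$ and $t\wedge Tr(-Y)=0$. So $B(W)$ is expressible from $W$. It is also $\Sigma_1$, since the parameter $L_\kappa$ bounds the quantifiers over clubs of ordinals below $\kappa$. If $W'\subseteq W$, then $t\mapsto t\wedge W'$ maps $B(W)$ into $B(W')$.

**Lemma 2.1.** $B(W)$ is a subalgebra of $P(W)/NS$ and is closed under small joins.

By an *ideal* we always mean one that is closed under small joins. It may be improper. The ideal generated by $\mathcal X$ consists of the elements below small joins of members of $\mathcal X$. It is $\Sigma_m$ if $\mathcal X$ is $\Sigma_m$, for $m\ge1$.

Say that $x$ is *bounded in* an ideal $\mathcal G$ if
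$$\exists g^*\in\mathcal G\ \ \forall g\in\mathcal G\quad x\wedge g\le g^* .$$
The elements bounded in $\mathcal G$ are closed downward and under small joins. Moreover:

(2.2) If $\mathcal G$ is generated by pairwise disjoint elements $u_\beta$, $\beta<\lambda$, then $x$ is bounded in $\mathcal G$ if and only if $x\wedge u_\beta=0$ for all large $\beta$.

The two main lemmas are the following.

**Lemma 2.3.** For every $W\subseteq A$ there are $W^+\subseteq W$ and a $\Sigma_1$ sequence $\langle g_\beta:\beta<\lambda\rangle$ of pairwise disjoint elements of $B(W^+)$ such that:

(a) $t\wedge g_\beta\neq0$ for every $\beta$ and every nonzero $t\in B(W)$.

(b) Let $\mathcal X_0,\mathcal X_1\subseteq B(W)$ be $\Sigma_1$, with $t_0\wedge t_1=0$ for all $t_0\in\mathcal X_0$ and $t_1\in\mathcal X_1$. Then some $c\in B(W^+)$ satisfies $t_0\wedge c=0$ and $t_1\wedge W^+\le c$ for all such $t_0,t_1$.

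By (a), the map $t\mapsto t\wedge W^+$ is injective on $B(W)$.

**Lemma 2.4.** For every $m\ge1$ there is a formula $\theta_m(t,W,\bar p)$ in the language of $\mathfrak R$ such that for every $W\subseteq A$:

(a) for every $\bar p$, the formula defines an ideal of $B(W)$;

(b) every $\Sigma_m$ ideal of $B(W)$ is defined in this way for some $\bar p$.

We first derive the Main Theorem from Lemmas 2.1, 2.3 and 2.4, and prove these lemmas afterwards.

Apply Lemma 2.3 twice, and let $W_1=A^+$ and $W_2=W_1^+$. Put
$$B'=B(W_2),\qquad B=\{t\wedge W_2:t\in B(W_1)\}\subseteq B' .$$
Complements are now taken in $B'$. The first application gives pairwise disjoint nonzero elements $e_\eta\in B$, $\eta<\lambda$. After reindexing along $<_L$, the second gives pairwise disjoint elements $z_a\in B'$, $a\in L_\lambda$, each of which meets every nonzero element of $B$. The element $z_a$ will represent the set $a$.

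Let $\mathcal E$ be the ideal of $B'$ generated by the $e_\eta$, and $\mathcal H$ the ideal generated by the $z_a$. Define:

- $x\approx y$ if the symmetric difference of $x$ and $y$ is bounded in $\mathcal E$;
- $x\perp y$ if some $t\in B$ satisfies $x\le t$ and $y\wedge t=0$;
- $\mathbb C=\{c\in B':\exists e\in\mathcal E\cap B\ \ \forall e'\in\mathcal E\cap B\ \ (c\wedge e')-e\in B\}$.

Thus $x\approx y$ means that $x\wedge e_\eta=y\wedge e_\eta$ for all large $\eta$. Likewise $c\in\mathbb C$ means that $c\wedge e_\eta\in B$ for all large $\eta$. The set $\mathbb C$ is a subalgebra closed under small joins.

Given a pair of ideals $\mathcal K_R,\mathcal K'_R$ of $B'$, write $x\perp_R y$ if
$$\exists e\in\mathcal E\ \ \forall u\in\mathcal K_R\ \ \forall u'\in\mathcal K'_R\qquad \big((x\wedge u)-e\big)\perp\big((y\wedge u')-e\big).\tag{2.5}$$

**Lemma 2.6.** For every nonempty definable $R\subseteq L_\lambda\times L_\lambda$ there are definable ideals $\mathcal K_R,\mathcal K'_R$ with the following property. Let $x,y\in B'$, and suppose that at most $\kappa$ pairs $(a,b)\in R$ have both $x\wedge z_a\neq0$ and $y\wedge z_b\ne0$. Then $x\perp_R y$ if and only if, for every $(a,b)\in R$,
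$$(x\wedge z_a\wedge e_\eta)\perp(y\wedge z_b\wedge e_\eta)\quad\text{for all large }\eta .$$

*Proof.* Call $\eta$ *bad* for $(x,y,a,b)$ if the displayed separation fails at $\eta$. Fix a definable list $\langle q_\zeta:\zeta<\lambda\rangle$ of all quadruples $(x,y,a,b)$ with $x,y\in B'$ and $(a,b)\in R$, in which each quadruple occurs $\lambda$ times.

Define a partial injection $k$ from $\lambda$ to $\lambda$ by recursion. Let $k(\eta)$ be the least $\zeta$ not used earlier such that $\eta$ is bad for $q_\zeta$, if there is one. If unboundedly many $\eta$ are bad for $q_\zeta$, then $\zeta$ is in the range of $k$. Otherwise $k$ would map all these $\eta$ injectively into $\zeta$.

For $\eta\in\operatorname{dom}k$, let $a_\eta,b_\eta$ be the last two entries of $q_{k(\eta)}$. Let $\mathcal K_R$ be generated by the elements $e_\eta\wedge z_{a_\eta}$, and $\mathcal K'_R$ by the elements $e_\eta\wedge z_{b_\eta}$.

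We claim that (2.5) holds if and only if the set
$$Z=\{\eta\in\operatorname{dom}k:\eta\text{ is bad for }(x,y,a_\eta,b_\eta)\}$$
is bounded. If (2.5) holds, apply it to the generators with large index $\eta$. Conversely, suppose $Z\subseteq\eta_0$. Let $e=\bigvee_{\eta<\eta_0}e_\eta$, and for $\eta\in\operatorname{dom}k\setminus\eta_0$ choose a separating element $t_\eta\le e_\eta$ in $B$. Any given $u,u'$ lie below joins of generators with indices less than some $\eta_1$. The join of the $t_\eta$ with $\eta<\eta_1$ then witnesses (2.5) for $u,u'$.

Now suppose each $(a,b)\in R$ has only boundedly many bad $\eta$. At most $\kappa$ pairs have any bad $\eta$, so $Z$ is bounded. If instead some $(a,b)\in R$ has unboundedly many bad $\eta$,  then every $\zeta$ with $q_\zeta=(x,y,a,b)$ equals $k(\eta)$ for some $\eta\in Z$. So $Z$ is unbounded. $\square$

We apply Lemma 2.6 to the three relations $=$, $\neq$ and $\notin$ on $L_\lambda$. Let
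$$\mathbb F=\{x\in\mathcal H: x\perp_{=}-x\}.$$

**Lemma 2.7.**

(a) If $c\in\mathbb C$ and $c\wedge z_a\approx0$, then $c\approx0$.

(b) An element $x\in\mathcal H$ belongs to $\mathbb F$ if and only if for each $a$ there is $x(a)\in\mathbb C$ with $x\wedge z_a\approx x(a)\wedge z_a$.

(c) Let $x,y\in\mathbb F$ and let $R$ be one of the three relations. Then $x\perp_R y$ if and only if $x(a)\wedge y(b)\approx0$ for all $(a,b)\in R$.

By (a), the coefficient $x(a)$ is unique up to $\approx$. For all but at most $\kappa$ many $a$ we have $x(a)\approx0$.

*Proof.* (a) holds because $z_a$ meets every nonzero element of $B$.

(b) An element of $\mathcal H$ meets at most $\kappa$ of the $z_a$, so Lemma 2.6 applies to the pair $x,-x$ and the relation $=$. If the coefficients exist, then for large $\eta$ the element $x(a)\wedge e_\eta$ gives the required separation.

Conversely, let $x\in\mathbb F$ and fix $a$. The sets
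$$\mathcal X_0=\{t\in B:t\wedge z_a\wedge x=0\},\qquad \mathcal X_1=\{t\in B:t\wedge z_a\le x\}$$
are $\Sigma_1$. If $t_i\in\mathcal X_i$, then $t_0\wedge t_1\wedge z_a=0$, so $t_0\wedge t_1=0$. Let $c\in B'$ be given by Lemma 2.3(b).

By Lemma 2.6, for every large $\eta$ there is $t\le e_\eta$ with $t\in\mathcal X_1$ and $e_\eta-t\in\mathcal X_0$. Then $c\wedge e_\eta=t$. Hence $c\in\mathbb C$ and $x\wedge z_a\approx c\wedge z_a$.

(c) For $t,t'\in B$ we have $(t\wedge z_a)\perp(t'\wedge z_b)$ if and only if $t\wedge t'=0$. Now apply Lemma 2.6. $\square$

Fix $m$ such that the eight ideals $\mathcal E,\mathcal H,\mathcal K_R,\mathcal K'_R$ are all $\Sigma_m$. A *presentation* is a tuple consisting of any $W_2\le W_1\le A$, together with parameters that define eight ideals of $B(W_2)$ by means of $\theta_m$. By Lemma 2.4(b), the objects constructed above come from a presentation, which we call *standard*.

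For an arbitrary presentation, define $B,B',\approx,\perp,\mathbb C,\perp_R,\mathbb F$ by the same formulas as before. By Lemma 2.4(a), the elements $\approx0$ always form an ideal. Also, $\mathbb F$ is always closed under small joins. Indeed, (2.5) for the pair $\bigvee x_i,\,-\bigvee x_i$ is witnessed by the joins of the witnesses $e$ and $t$ for the pairs $x_i,-x_i$.

Each presentation determines a forcing relation, as follows.

- A *condition* is an element $p\in\mathbb C$ with $p\not\approx0$. Conditions are ordered by $\le$.
- A *name* is an element $x\in\mathbb F$ such that $x\perp_{\neq}x$, and $p\wedge x\not\approx0$ for every condition $p$.
- For names $x,y$, let $p\Vdash x\in y$ if the conditions $q$ with $(q\wedge x)\perp_{\notin}y$ are dense below $p$.

Extend $\Vdash$ to all $\in$-formulas by the usual clauses, with quantifiers ranging over names. Equality abbreviates "having the same elements". For each formula, the forcing relation is expressible from the presentation, uniformly and effectively.

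A generic filter $G$ on the conditions determines a structure $\mathfrak M_G$ on the set of names. A formula holds in $\mathfrak M_G$ if and only if some member of $G$ forces it. When speaking of isomorphism, we identify equal names.

We next give a first-order requirement on presentations which ensures that $\mathfrak M_G\cong L_\lambda$. Fix a sentence $\sigma$, true in $L_\lambda$, that includes extensionality and says that the ordinals are linearly ordered. We also require that any model of $\sigma$ whose ordinals are well-ordered be isomorphic to a level of $L$. A suitable finite fragment of $ZF^-+V=L$ will do.

A name $x$ is a *successor* of $h\in\mathbb F$ if:

- every condition forces that $x$ is an ordinal, and $x\wedge h\approx0$;
- whenever $p$ forces that $y$ is an ordinal and $p\wedge y\wedge h\approx0$, then $p\Vdash y\notin x$.

An ideal $\mathcal J$ of $B'$ is *inductive* if each of its elements lies below some $h\in\mathcal J\cap\mathbb F$ that has a successor in $\mathcal J$.

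Suppose that every $h\in\mathbb F$ has a successor. We can then define, for $\xi<\lambda$,
$$h_\xi=\bigvee_{\nu<\xi}x_\nu,\qquad x_\xi=\text{the $<_L$-least successor of }h_\xi .$$
The ideal $\mathcal J^*$ generated by the $x_\xi$ is inductive. It is defined over $L_\lambda$ by a single formula with the presentation as a parameter. So we can fix $r$, independent of the presentation, such that $\mathcal J^*$ is $\Sigma_r$.

Call a presentation *correct* if the following hold.

(C1) There are conditions and names, and every condition forces $\sigma$.

(C2) $p\Vdash x\neq y$ if and only if $p\wedge x\wedge y\approx0$.

(C3) Every $h\in\mathbb F$ has a successor.

(C4) If $\mathcal J$ is an inductive ideal of $B'$ defined by $\theta_r$, and $p$ forces that $y$ is an ordinal, then $p\wedge y\wedge h\not\approx0$ for some $h\in\mathcal J$.

Correctness is expressible.

**Lemma 2.8.** For a correct presentation, $\mathfrak M_G\cong L_\lambda$ for every generic $G$.

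*Proof.* By (C2), and since the elements $\approx0$ form an ideal,
$$p\wedge y\wedge h_\xi\approx0\quad\text{if and only if}\quad p\Vdash y\ne x_\nu\ \text{ for all }\nu<\xi .$$
So in $\mathfrak M_G$ the name $x_\xi$ is an ordinal different from all earlier $x_\nu$.

Suppose $p$ forces that $y$ is an ordinal less than $x_\xi$. By the definition of a successor, $q\wedge y\wedge h_\xi\not\approx0$ for every condition $q\le p$. So densely many conditions below $p$ force $y=x_\nu$ for some $\nu<\xi$. It follows by induction that $x_\xi$ is the $\xi$-th ordinal of $\mathfrak M_G$.

By (C4) applied to $\mathcal J^*$, the same density argument shows that every ordinal of $\mathfrak M_G$ equals some $x_\xi$. The ordinals therefore have order type $\lambda$, and (C1) finishes the proof. $\square$

**Lemma 2.9.** The standard presentation is correct.

*Proof.* We use Lemma 2.7 throughout. Each $z_a$ is a name.

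Say that a condition $q$ *gives the name $x$ the value $a$* if $q-x(a)\approx0$. The coefficients of a name are pairwise disjoint modulo $\approx$, so this value is unique. The conditions that give $x$ a value are dense. Indeed, $p\wedge x\not\approx0$, and $x$ is a small join of elements $x\wedge z_a$, so some $p\wedge x(a)$ is a condition.

If $q$ gives $x,y$ the values $a,b$, then $(q\wedge x)\perp_\notin y$ if and only if $a\in b$. So passing to values is an isomorphism of $\mathfrak M_G$ with $L_\lambda$. This proves (C1).

For (C2), note that $p\wedge x\wedge y\approx0$ if and only if $p\wedge x(a)\wedge y(a)\approx0$ for all $a$. This says that no extension of $p$ gives $x$ and $y$ the same value.

For (C3), let $h\in\mathbb F$ and choose $\rho<\lambda$ with $h(\rho)\approx0$. For $\xi\le\rho$ let
$$c_\xi=\Big(\bigwedge_{\nu<\xi}h(\nu)\Big)-h(\xi).$$
The $c_\xi$ are pairwise disjoint and their join is $\approx1$. So $x=\bigvee_{\xi\le\rho}(c_\xi\wedge z_\xi)$ is a name for an ordinal, and $x\wedge h\approx0$. Suppose $q\wedge y\wedge h\approx0$ and $q$ gives $x,y$ the ordinal values $\xi,\nu$. Then $q-c_\xi\approx0$ and $q\wedge h(\nu)\approx0$, so $\xi\le\nu$. Thus $x$ is a successor of $h$.

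For (C4), let $\mathcal J$ be inductive. We show by induction on $\xi<\lambda$ that there is $j_\xi\in\mathcal J$ with $z_\xi-j_\xi\approx0$.

Take $h\in\mathcal J\cap\mathbb F$ above $\bigvee_{\nu<\xi}j_\nu$, with a successor $x\in\mathcal J$. For $\nu<\xi$ we have $h(\nu)\approx1$, and hence $x(\nu)\approx0$. Let $p=-(h(\xi)\vee x(\xi))$, and suppose that $p\not\approx0$. Since $p\wedge z_\xi\wedge h\approx0$, the condition $p$ forces $z_\xi\notin x$. But no extension of $p$ gives $x$ a value $\le\xi$, a contradiction. So $p\approx0$, and we can take $j_\xi=h\vee x$.

Finally, if $q\le p$ gives $y$ the value $\xi$, then $q\wedge y\wedge j_\xi\not\approx0$. This proves (C4). $\square$

By Lemmas 2.8 and 2.9, a sentence $\varphi$ holds in $L_\lambda$ if and only if
$$\mathfrak R\models\text{“in some correct presentation, every condition forces }\varphi\text{”}.$$
This is the required reduction.

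We now return to Lemmas 2.1, 2.3 and 2.4. The first step is a sufficient condition for membership in $B(W)$.

**Definition.** A function $f:W\to2$ is *local* if there are a set $X\subseteq L_\kappa$ and $\Sigma_1$ formulas $\varphi_0,\varphi_1$ such that, for all but nonstationarily many $\gamma\in W$ and for both $i<2$,
$$f(\gamma)=i\iff\varphi_i(\mu,\gamma,X\cap L_\gamma).$$

Finitely many sets $X$ can be merged into one. Note that "$Y(\gamma)=0$" and "$Y(\gamma)=1$" are both $\Sigma_1$ statements about $\gamma$ and $Y\cap\gamma$.

**Lemma 2.10.** If $f:W\to2$ is local, then $f^{-1}\{1\}\in B(W)$.

*Proof.* The $<_L$-increasing enumeration of $L_\kappa$ is $\Sigma_1$ and maps $\gamma$ onto $L_\gamma$ for club many $\gamma$. So we may assume that $X\subseteq\kappa$.

By Jensen [9] there is a $\square_\mu$-sequence $\langle C_\alpha\rangle$. That is, for limit $\alpha<\kappa$ the set $C_\alpha$ is a club in $\alpha$ of order type at most $\mu$, and $C_\beta=C_\alpha\cap\beta$ for every limit point $\beta$ of $C_\alpha$. Fix also surjections $s_\beta:\mu\to\beta$ for $0<\beta<\kappa$.

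When $\xi_\alpha=\operatorname{otp}C_\alpha$ is less than $\mu$, put
$$w_\alpha=\{s_\beta(\nu):0<\beta\in C_\alpha,\ \nu<\xi_\alpha\}.$$
Let $\gamma_\alpha=\operatorname{otp}w_\alpha$, and let $X_\alpha\subseteq\gamma_\alpha$ be the image of $X\cap w_\alpha$ under the collapse of $w_\alpha$.

Consider the least level of $L$, if there is one, that contains $\xi_\alpha,\gamma_\alpha,X_\alpha$ and satisfies $\varphi_0\vee\varphi_1$ of these parameters. Put $\alpha$ into $Y$ if this level exists and satisfies $\varphi_1$.

Let $\gamma\in W$ be a point at which the equivalences in the definition hold, and let $i=f(\gamma)$. We show that $Y(\gamma)=i$. By $\Sigma_1$ absoluteness, $L_\kappa$ satisfies $\varphi_i\wedge\neg\varphi_{1-i}$ of $(\mu,\gamma,X\cap\gamma)$.

Take a continuous $\in$-chain, of length $\mu$, of models $H\prec L_\kappa$ such that $|H|<\mu$, $H\cap\mu\in\mu$, and $H$ contains $\gamma$, $C_\gamma$, $X\cap\gamma$ and $\langle s_\beta:0<\beta<\gamma\rangle$. The ordinals $\alpha=\sup(H\cap\gamma)$ form a club in $\gamma$. For each of them,
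$$C_\alpha=C_\gamma\cap H,\qquad \xi_\alpha=H\cap\mu,\qquad w_\alpha=H\cap\gamma .$$

By condensation, the collapse of $H$ is a level of $L$ that satisfies $\varphi_i\wedge\neg\varphi_{1-i}$ of $(\xi_\alpha,\gamma_\alpha,X_\alpha)$. No lower level satisfies $\varphi_{1-i}$, because this formula is $\Sigma_1$. So $\alpha\in Y$ if and only if $i=1$. $\square$

**Proof of Lemma 2.1.** The complement of a code is a code for the complement.

Let $Y_i$, $i<\kappa$, be $W$-codes. For all but nonstationarily many $\gamma\in W$, every $Y_i(\gamma)$ with $i<\gamma$ is defined. Such a $\gamma$ belongs to the diagonal union of the $[Y_i]$ if and only if $Y_i(\gamma)=1$ for some $i<\gamma$. It lies outside if and only if there is a $\gamma$-sequence of clubs witnessing $Y_i(\gamma)=0$ for all $i<\gamma$. Both statements are $\Sigma_1$, so Lemma 2.10 applies. $\square$

The next lemma provides a diamond sequence that guesses on all positive members of $B(W)$ at once. Its sets of correct guesses are traces, relative to its domain.

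**Lemma 2.11.** Let $W\subseteq A$ and let $\mathcal I$ be a $\Sigma_1$ ideal of $B(W)$. There are $D\subseteq W$ and $F=\langle F_\gamma:\gamma\in D\rangle$ such that the sets $G_s=\{\gamma\in D:F_\gamma=s\cap\gamma\}$, for $s\subseteq\kappa$, satisfy:

(a) $t\wedge D=0$ for every $t\in\mathcal I$;

(b) $t\wedge G_s\ne0$ for every $t\in B(W)\setminus\mathcal I$ and every $s$;

(c) $G_s\in B(D)$ for every $s$;

(d) Lemma 2.3(b) holds with $W^+=D$.

*Proof.* Fix $P\subseteq\kappa$ and a $\Delta_0$ formula $\psi$ such that a $W$-code $Y$ has $[Y]\in\mathcal I$ if and only if $\psi(\kappa,P,Y,w)$ holds for some $w\in L_\lambda$. For $\gamma\in A$, let $M_\gamma$ be the least level of $L$ that contains a map of $\mu$ onto $\gamma$.

We define $D$ and $F$ by recursion. Suppose they are known below $\gamma\le\kappa$.

A *$\gamma$-item* is a triple $(Y,C,w)$ in which $Y\subseteq\gamma$, $C$ is a club in $\gamma$, and for every $\delta\in C\cap W$ the value $Y(\delta)$ is defined, as witnessed by a club belonging to $L_\gamma$. A $\gamma$-item is

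- a *veto* if $\psi(\gamma,P\cap\gamma,Y,w)$ holds;
- a *challenge* if it is not a veto, $w\subseteq\gamma$, and no $\delta\in C\cap D$ has both $Y(\delta)=1$ and $F_\delta=w\cap\delta$.

These notions are $\Delta_0$ in the parameters $\gamma$, $L_\gamma$, $P\cap\gamma$, $W\cap\gamma$ and $F\restriction\gamma$.

Put $\gamma\in W$ into $D$ if there is a $\gamma$-challenge $v=(Y,C,w)\in M_\gamma$ such that:

- $Y(\gamma)=1$;
- for every $\gamma$-item $(Y',C',w')<_Lv$, the value $Y'(\gamma)$ is defined, and it is $0$ if that item is a veto or a challenge.

There is at most one such $v$. Call it $v_\gamma$, and let $F_\gamma=w$. This completes the recursion.

For $\gamma\in D$, the item $v_\gamma$ and the table of values $Y'(\gamma)$ of all earlier items are uniformly $\Sigma_1$-definable from $\mu$, $\gamma$, $P\cap\gamma$, $W\cap\gamma$ and $F\restriction\gamma$. The existential witness consists of $M_\gamma$ and a family of clubs of $\gamma$. Since $F\restriction\gamma=F\cap L_\gamma$ on a club, the characteristic function of $G_s$ on $D$ is local. So (c) follows from Lemma 2.10.

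Call $N\prec L_\lambda$ a *$\gamma$-model* if $N\cap\kappa=\gamma$ and $P,W,F\in N$. Any given element of $L_\lambda$ belongs to a $\gamma$-model for club many $\gamma$.

Let $\gamma\in W$, let $N$ be a $\gamma$-model, and let $\pi$ be its transitive collapse. Then $\pi[N]$ is a level of $L$ in which $\gamma=\mu^+$, so $\pi[N]\subseteq M_\gamma$. The map $\pi$ sends the $\kappa$-items, vetoes and challenges in $N$ onto the $\gamma$-items, vetoes and challenges in $\pi[N]$. If $(Y,C,w)\in N$ is a $\kappa$-item, then $\pi(Y)=Y\cap\gamma$ and $\gamma\in C$, so $Y(\gamma)$ is defined. We claim:

(2.12) If $\gamma\in D$ and $N$ is a $\gamma$-model, then every element of $\pi[N]$ is $<_Lv_\gamma$.

Otherwise $v_\gamma=\pi(Y,C,w)$ for some $\kappa$-challenge $(Y,C,w)\in N$. But then $\gamma\in C\cap D$, $Y(\gamma)=1$ and $F_\gamma=w\cap\gamma$, contrary to the definition of a challenge.

(a) Let $[Y]\in\mathcal I$. There is a $\kappa$-veto $v=(Y,C,w)$. If $\gamma\in D$ and $v$ belongs to a $\gamma$-model, then $\pi(v)<_Lv_\gamma$ by (2.12). So $Y(\gamma)=0$.

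(b) Suppose that $[Y]\notin\mathcal I$ and $[Y]\wedge G_s=0$. Then $(Y,C,s)$ is a $\kappa$-challenge for a suitable $C$. So we may let $v=(Y,C,w)$ be the $<_L$-least $\kappa$-challenge with $[Y]\notin\mathcal I$.

There are at most $\kappa$ vetoes and challenges $(Y',C',w')<_Lv$, and each has $[Y']\in\mathcal I$. So $[Y]$ is not below the diagonal union of these sets $[Y']$. We can therefore find $\gamma\in[Y]$ and a $\gamma$-model $N\ni v$ such that $\gamma\notin[Y']$ for all of these vetoes and challenges that lie in $N$. Then $\pi(v)$ meets the requirements for $v_\gamma$. Hence $\gamma\in D$ and $v_\gamma\in\pi[N]$, contradicting (2.12).

(d) Choose $P'\subseteq\kappa$ and $\Delta_0$ formulas $\psi_0,\psi_1$ that define $\mathcal X_0,\mathcal X_1$ in the way that $P,\psi$ define $\mathcal I$. Say that a $\gamma$-item $(Y,C,w)$ has *type $i$* if $\psi_i(\gamma,P'\cap\gamma,Y,w)$ holds.

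For $\gamma\in D$, consider the least $\gamma$-item $(Y,C,w)<_Lv_\gamma$ that has a type and satisfies $Y(\gamma)=1$. Let $f(\gamma)=1$ if this item exists and has type $1$, and let $f(\gamma)=0$ otherwise. The function $f$ is computed from $v_\gamma$, the table of earlier values and the parameters, so it is local. By Lemma 2.10, $c=f^{-1}\{1\}$ belongs to $B(D)$.

Let $[Y]\in\mathcal X_i$, and let $v=(Y,C,w)$ be a $\kappa$-item of type $i$. Let $\gamma\in D\cap[Y]$, and let $N$ be a $\gamma$-model containing $v$ and $P'$. It suffices to show that $f(\gamma)=i$.

By (2.12), $\pi(v)<_Lv_\gamma$. So the item that determines $f(\gamma)$ exists, and it is $\pi(v')$ for some $v'=(Y',C',w')\in N$. If $v'$ had type $1-i$, then $[Y]\cap[Y']$ would be disjoint from a club belonging to $N$. But $\gamma$ lies in $[Y]\cap[Y']$ and in every such club. Hence $f(\gamma)=i$. $\square$

**Proof of Lemma 2.3.** Apply Lemma 2.11 with $\mathcal I=\{0\}$, and let $W^+=D$. Let $g_\beta=G_s$, where $s$ is the $\beta$-th subset of $\kappa$ under $<_L$. If $s\ne s'$, then $G_s\cap G_{s'}$ is bounded. So the $g_\beta$ are pairwise disjoint modulo $NS$. $\square$

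**Proof of Lemma 2.4.** Let $\theta_1(t,W,D)$ say that $t\in B(W)$ and $t\wedge D=0$. This always defines an ideal. By Lemma 2.11(a) and (b), it defines every $\Sigma_1$ ideal.

Given $\theta_m$, let $\theta_{m+1}(t,W,W',\bar p)$ say that $t\in B(W)$ and that $t$ is bounded in the ideal defined by $\theta_m(\,\cdot\,,W\wedge W',\bar p)$. This too always defines an ideal.

Now let $\mathcal I$ be an ideal of $B(W)$ defined by a $\Sigma_{m+1}$ formula $\chi$. Let $T$ be the set of $\beta<\lambda$ such that $L_\beta\prec_{\Sigma_{m-1}}L_\lambda$ and $L_\beta$ contains $W$, $L_\kappa$ and the parameters of $\chi$. For $\beta\in T$ let
$$d_\beta=\bigvee\{t\in L_\beta:\ L_\beta\models\text{“}t\in B(W)\text{ and }\chi(t)\text{”}\}.$$
Here "$t\in B(W)$" stands for its $\Sigma_1$ definition, so $d_\beta\in B(W)$. The sequence $\langle d_\beta:\beta\in T\rangle$ is $\Sigma_m$.

A true $\Pi_m$ statement holds in every $L_\beta$, $\beta\in T$, that contains its parameters. So each $t\in\mathcal I$ is below $d_\beta$ for all large $\beta\in T$. On the other hand, $d_\beta\in\mathcal I$ for the unboundedly many $\beta\in T$ with $L_\beta\prec L_\lambda$. Therefore, for $t\in B(W)$,
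$$t\in\mathcal I\iff t\le d_\beta\ \text{ for all large }\beta\in T .$$

Take $W^+$ and $\langle g_\beta\rangle$ from Lemma 2.3. Let $\mathcal G$ be the ideal of $B(W^+)$ generated by the pairwise disjoint elements $g_\beta-d_\beta$, $\beta\in T$. It is $\Sigma_m$, so it is defined by an instance of $\theta_m$.

By Lemma 2.3(a), an element $t\in B(W)$ is disjoint from $g_\beta-d_\beta$ if and only if $t\le d_\beta$. So by (2.2), $t\in\mathcal I$ if and only if $t$ is bounded in $\mathcal G$. Thus $\mathcal I$ is defined by an instance of $\theta_{m+1}$. $\square$

The proof of the Main Theorem is complete.

## 3. Negative results

We continue to assume $V=L$ and keep the notation of Section 2. The first two propositions rule out weaker kinds of description of the reflection ordering. The first shows that the problem at $\omega_{n+1}$ cannot be reduced to the problem at $\omega_n$.

**Proposition 3.1.** For $n\ge2$, the theory of $\mathfrak R_{n+1}$ has strictly greater Turing degree than the theory of $\mathfrak R_n$.

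*Proof.* By the Main Theorem, we may compare the theories of $L_{\omega_{n+2}}$ and $L_{\omega_{n+1}}$ instead. The smaller structure is an element of the larger one and is definable there without parameters. So its theory reduces to that of the larger one. Moreover, every set recursive in its theory is definable in $L_{\omega_{n+2}}$ without parameters. By Tarski's theorem, the theory of $L_{\omega_{n+2}}$ is not such a set. $\square$

**Proposition 3.2.** There is no $k$ such that every formula is equivalent in $\mathfrak R_n$ to one with at most $k$ alternations of quantifiers, even if parameters are allowed.

*Proof.* Otherwise there would be an $m\ge1$ such that every set expressible with parameters is $\Sigma_m$. Choose a definable $Z\subseteq\lambda$ that is not $\Sigma_m$. The ideal $\mathcal I$ of $B'$ generated by $\{e_\eta:\eta\in Z\}$ is expressible by Lemma 2.4. But $\eta\in Z$ if and only if $e_\eta\in\mathcal I$, so $\mathcal I$ is not $\Sigma_m$. $\square$

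The last proposition explains why we used Boolean values in Section 2. The algebras $B(W)$ have no points that could serve as the elements of an interpreted structure.

**Proposition 3.3.** No proper ideal of $B(W)$ that is closed under small joins is prime.

*Proof.* For $\xi<\mu$ and $\beta<\kappa$, let $t_{\xi,\beta}$ be the set of $\gamma\in W$ such that $\beta$ is the $\xi$-th element of $C_\gamma$. By coherence, the set of all limit $\alpha$ such that $\beta$ is the $\xi$-th element of $C_\alpha$ is a code for $t_{\xi,\beta}$.

For each $\xi$ we have $\bigvee_\beta t_{\xi,\beta}=W$. A proper prime ideal would therefore contain $W-t_{\xi,\beta_\xi}$ for some $\beta_\xi$. The intersection of the sets $t_{\xi,\beta_\xi}$, $\xi<\mu$, has at most one point. So the ideal would contain $W$, a contradiction. $\square$

We do not know whether the theory of $\mathfrak R_3$ is decidable in the model of [8], or whether it is consistent that the theories of all the $\mathfrak R_n$ are decidable.
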